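# The attractor conjecture for toric Calabi–Yau threefolds and local del Pezzo surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The refined Donaldson–Thomas invariants of a quiver with potential are determined, in every stability chamber, by its attractor invariants. We compute the attractor invariants of every consistent dimer model whose toric threefold has a compact divisor, and of every geometric helix on every del Pezzo surface. This proves conjectures of Beaujard–Manschot–Pioline, Mozgovoy–Pioline and Descombes. The main step holds for three-dimensional graded noncommutative crepant resolutions with primitive rank vector: on a suitable crepant resolution, self-stability forces the support cycle of a module to be anti-nef, and the negativity lemma applies. We also show that the conjectured vanishing fails for a nonabelian McKay quiver.

## 1. Introduction

Nagao [N] computed the wall-crossing of Donaldson–Thomas (DT) invariants for a family of toric Calabi–Yau threefolds without compact divisors. There the Euler form of the quiver vanishes, and the answer is a product over an affine root system. When there is a compact divisor, the Euler form is nonzero and the BPS invariants $\Omega_\theta(d)$ depend on the stability parameter $\theta$ in a complicated way.

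Let $(Q,W)$ be a quiver with potential. Put
$$\langle d,d'\rangle=\sum_{a:i\to j}(d'_id_j-d_id'_j),\qquad \theta_d=\langle-,d\rangle .$$
Call $d$ *central* if $\theta_d=0$. The *attractor invariant* $\Omega_*(d)$ is the refined BPS invariant for a small generic perturbation of $\theta_d$. The flow tree formula [AB1] expresses every $\Omega_\theta(d)$ as an explicit finite sum in the attractor invariants. So the problem of extending Nagao's computation to all toric Calabi–Yau threefolds is the problem of finding $\Omega_*$.

The *attractor conjecture* predicts that $\Omega_*(d)=0$ unless $d$ is central or is a basis vector $e_i$. It was formulated for local del Pezzo surfaces by Beaujard, Manschot and Pioline [BMP]; see [MP, Conjectures 1.1 and 1.2]. Mozgovoy and Pioline [MP] extended it to toric threefolds, and Descombes [De, Conjecture 1.3] conjectured the value of every attractor invariant in the toric case.

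### Previous results

- Bousseau, Descombes, Le Floch and Pioline proved the conjecture for local $\mathbb P^2$ [BDLP, Theorem 1]. Local $\mathbb P^1\times\mathbb P^1$ is studied in [LPR].
- The recent preprint [R] treats one fixed quiver for each of the five toric del Pezzo surfaces and for the weak del Pezzo surface $\mathrm{PdP}_2$. All these threefolds are toric and have exactly one compact divisor.
- For general toric threefolds, Descombes [De, Theorem 1.2] determined the invariants up to an unknown self-dual term. The values on multiples of the class of a point are known [BBS, MP, De].

### Results

Let $(Q,W)$ come from a consistent dimer model on the torus, with lattice polygon $\Delta$, and put $\delta=(1,\dots,1)$. A side $z$ of $\Delta$ of lattice length $\ell_z$ corresponds to $\ell_z$ parallel zigzag paths. They cut the torus into cyclically ordered strips. For $k\in\mathbb Z/\ell_z$, let $\alpha^z_k$ be the indicator vector of the vertices of $Q$ in the $k$-th strip. Put
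$$\Phi_z=\{\alpha^z_{k+1}+\dots+\alpha^z_{k+s}+n\delta\;:\;k\in\mathbb Z/\ell_z,\ 0<s<\ell_z,\ n\ge0\}.$$
These are the positive real roots of an affine root system of type $A_{\ell_z-1}$. Let $\mathbb L$ be the class of the affine line.

**Theorem A.** *Suppose $\Delta$ has $g\geq1$ interior and $b$ boundary lattice points. Then*
$$\sum_d\Omega_*(d)x^d=\sum_{i\in Q_0}x^{e_i}+\Big(\mathbb L^{3/2}+(g+b-3)\mathbb L^{1/2}+g\,\mathbb L^{-1/2}\Big)\sum_{n\ge1}x^{n\delta}+\mathbb L^{1/2}\sum_z\sum_{d\in\Phi_z}x^d .$$

This is Descombes' conjecture. We quote the known coefficient of $x^{n\delta}$ and prove everything else.

**Theorem B.** *Let $X$ be a smooth projective surface with $-K_X$ nef and big. Let $(Q,W)$ be the quiver with potential of any geometric helix of vector bundles on $X$, and let $\delta$ be the dimension vector of a point.*

1. *We have $\Omega_*(e_i)=1$, and $\Omega_*(d)=0$ for every other non-central $d$.*
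2. *If $X$ is a del Pezzo surface of Picard rank $\rho$, then*
$$\sum_d\Omega_*(d)x^d=\sum_{i\in Q_0}x^{e_i}+\big(\mathbb L^{3/2}+\rho\,\mathbb L^{1/2}+\mathbb L^{-1/2}\big)\sum_{n\ge1}x^{n\delta}.$$

The non-central part of Theorem A follows from a general result on noncommutative crepant resolutions (NCCRs).

**Theorem C.** *Let $(Q,W)$ be a graded NCCR in the sense of §3, with rank vector $\delta$. Suppose $d$ is non-central and $\Omega_*(d)\ne0$.*

1. *We have $d\in\mathbb Q_{>0}u+\mathbb Q\delta$ for a dimension vector $0<u<\delta$. In particular, the parameters $\theta_d$ of such $d$ lie on finitely many rays.*
2. *If $\delta=(1,\dots,1)$, then $d$ is a multiple of some $e_i$.*

Part 1 applies to the McKay quiver of every finite subgroup of $SL_3(\mathbb C)$. In §7 we show that the conclusion of part 2 fails for the simple group of order 168.

Together with [AB1], Theorem A and Theorem B(2) give formulas for all refined BPS invariants in all chambers. They also show that these quivers have *trivial attractor invariants* in the sense of Argüz and Bousseau [AB2]. Hence the stability scattering diagram, with its central walls removed, is equivalent to the cluster scattering diagram [AB2, Theorem 1.22]. Triviality is also the hypothesis on $(Q,W)$ in their correspondence between DT invariants and punctured Gromov–Witten invariants.

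### The idea

We realize a module $M$ of dimension vector $d$ as a complex on a crepant resolution whose points are $\theta_d$-semistable modules. The parameter $\theta_d$ defines a nef divisor class on this resolution, and that class is *minus the two-dimensional support cycle of $M$*. By the negativity lemma, the cycle is effective and contains the whole central fibre. For a suitable perturbation of $\theta_d$, this forces a semistable $M$ to map nontrivially to every point of the central fibre. Very few modules can do so.

Testing a complex against point modules is a technique from [BKR]. The wall analysis in §5 is related to [CI, IU1]. Choosing an exceptional collection adapted to $d$, as in §6, is an idea from [BMP].

## 2. Conventions

We work over $\mathbb C$. Let $A$ be the Jacobi algebra of $(Q,W)$. Let $S_i$ and $P_i$ be the simple and projective modules at the vertex $i$, so that $\operatorname{Hom}(P_i,M)=M_i$. Modules other than projectives are finite-dimensional. We evaluate linear forms on modules through their dimension vectors, and write $|d|=\sum d_i$.

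A module $M$ is *$\theta$-semistable* if $\theta(M)=0$ and $\theta(N)\le0$ for all submodules $N$ [Ki]. It is *stable* if the inequality is strict for $0\neq N\neq M$. The semistable modules form an abelian category of finite length whose simple objects are the stable modules.

We use the following observation repeatedly. Among modules of bounded dimension with $\theta(M)=0$, semistability for a sufficiently small perturbation of $\theta$ implies $\theta$-semistability.

Call $\theta\in d^\perp$ *$d$-generic* if $\theta(e)\neq0$ for every $0<e\le d$ not proportional to $d$. Let $\mathfrak M^\theta_e$ be the stack of $\theta$-semistable $A$-modules of dimension vector $e$. Its virtual class is the class of the compactly supported cohomology of the normalized vanishing cycle complex of $\operatorname{Tr}W$. For $d$-generic $\theta$, the BPS invariants [DM, De] are defined by
$$\sum_{e\in\mathbb Q_{\ge0}d}[\mathfrak M_e^\theta]_{\rm vir}\,x^e=\operatorname{Exp}\Big(\sum_{e\in\mathbb Q_{>0}d}\frac{\Omega_\theta(e)\,x^e}{\mathbb L^{1/2}-\mathbb L^{-1/2}}\Big)\quad\text{in degrees }e\le d.\tag{1}$$
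We set $\Omega_*(d)=\Omega_\theta(d)$ for $d$-generic $\theta$ sufficiently close to $\theta_d$. This does not depend on the perturbation [MP, Theorem 3.7], so we are free to choose it. If $d$ is central, any $d$-generic $\theta$ may be used, after rescaling.

Two consequences of (1) will be used.

- If $\Omega_\theta(d)\ne0$, there is a $\theta$-semistable $A$-module of dimension vector $d$. Indeed, $d$ must be a sum of dimension vectors of semistable modules, and we take their direct sum.
- If there is no loop at $i$, then $\Omega_*(e_i)=1$ and $\Omega_*(ke_i)=0$ for $k>1$.

## 3. Modules as complexes on a crepant resolution

We call $(Q,W)$ a *graded NCCR* if the following three conditions hold.

**(a)** The arrows have positive degrees for which $W$ is homogeneous.

**(b)** The algebra $A\cong\operatorname{End}_R(\bigoplus_{i\in Q_0}N_i)$ is an NCCR [VdB] of a finitely generated normal Gorenstein domain $R$ of dimension three, and $\delta=(\operatorname{rank}N_i)_i$ is primitive.

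**(c)** The Koszul complex of $(Q,W)$ is exact. Thus every module has the resolution
$$0\to\bigoplus_iP_i\otimes M_i\to\bigoplus_{a:i\to j}P_i\otimes M_j\to\bigoplus_{a:i\to j}P_j\otimes M_i\to\bigoplus_iP_i\otimes M_i\to M\to0.\tag{2}$$

These conditions hold for consistent dimer models, with $\delta=(1,\dots,1)$ [Br, Da1, IU2]. There one can take the degree of an arrow to be the number of perfect matchings containing it. They also hold for McKay quivers of finite subgroups of $SL_3(\mathbb C)$ [Gi, VdB].

By (2), a module $M$ of dimension vector $m$ has class $\sum_i\langle m,e_i\rangle[P_i]$. Hence $\chi(M,N)=\langle\dim M,\dim N\rangle$.

The centre $R$ is graded with $R_0=\mathbb C$. Let $o\in\operatorname{Spec}R$ be the unique $\mathbb C^*$-fixed point. We use the following theorem of [BKR] and [VdB, Theorem 6.3.1]; for dimer models see also [IU1].

> Let $\zeta$ be $\delta$-generic. The component $Y$ of the moduli space of $\zeta$-stable modules of dimension vector $\delta$ that dominates $\operatorname{Spec}R$ is a projective crepant resolution of $\operatorname{Spec}R$. If $\mathcal V=\bigoplus\mathcal V_i$ is the tautological bundle, then $R\Gamma(\mathcal V\otimes-)$ is an $R$-linear equivalence from $D^b(\operatorname{coh}Y)$ to the bounded derived category of finitely generated $A$-modules.

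We identify the two categories. Then $P_i=\mathcal V_i^\vee$, the skyscraper sheaf $\mathcal O_y$ is the stable module parametrized by $y$, and finite-dimensional modules have compact support.

Let $Y_o$ be the fibre over $o$. It is connected and projective, and it contains the support of every $S_i$. It also contains every compact surface in $Y$. Indeed, such a surface is one of the finitely many exceptional divisors, so the point to which it maps is $\mathbb C^*$-fixed.

A module supported away from $Y_o$ has zero Euler pairing with every $S_i$, so its dimension vector is central. In particular, $\delta$ is central.

For a module $M$, let $\operatorname{div}M$ be the alternating sum of the two-dimensional support cycles of its cohomology sheaves. This divisor is supported in $Y_o$ and represents $c_1(M)$. For $\theta\in\delta^\perp$ put
$$H_\theta=-\sum_i\theta(e_i)\,c_1(\mathcal V_i).$$
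The formula for the class of $M$ gives the basic numerical identity
$$\operatorname{div}M\equiv-H_{\theta_m},\qquad m=\dim M.\tag{3}$$

**Lemma 1.** *Let $M$ be a module.*

1. *Suppose $\operatorname{Hom}(\mathcal O_y,M)=\operatorname{Hom}(M,\mathcal O_y)=0$. Then near $y$ we have $M\cong F[1]$, where $F$ is zero or a pure two-dimensional sheaf. So a prime divisor through $y$ has coefficient $\le0$ in $\operatorname{div}M$, and coefficient $<0$ if it lies in $\operatorname{supp}M$.*
2. *Suppose $M\neq0$, $\dim\operatorname{supp}M\le1$, and $\operatorname{Hom}(\mathcal O_y,M)=0$ for all $y$. Then $M$ is a pure one-dimensional sheaf.*

*Proof.* Both $M$ and $\mathcal O_y$ are modules. By Serre duality, $\operatorname{Ext}^k(M,\mathcal O_y)$ therefore vanishes for $k\notin[0,3]$, and $\operatorname{Ext}^3(M,\mathcal O_y)=\operatorname{Hom}(\mathcal O_y,M)^*$. In both cases a minimal free resolution at $y$ represents $M$ locally by a complex of vector bundles
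$$V^{-2}\to V^{-1}\to V^0 .$$
The first map is injective because $M$ is generically zero. Its cokernel $F$ has projective dimension at most one, so it has no associated point of codimension $\ge2$.

In case 1 we have $V^0=0$, which gives the claim. In case 2, $\mathcal H^{-1}(M)$ is a subsheaf of $F$ supported in codimension $\geq 2$, so it vanishes. Then $M$ is a sheaf of projective dimension at most two, so it has no closed associated point. ∎

**Lemma 2.** *Let $f:P\to P'$ be a map of finitely generated projective modules. If $\operatorname{Hom}(f,\mathcal O_y)$ is bijective for all $y\in Y_o$, then $\operatorname{Hom}(f,S_i)$ is bijective for all $i$.*

*Proof.* The support of the cone of $f$ is disjoint from $Y_o$, hence from the support of $S_i$. ∎

**Lemma 3.** *Suppose every $\mathcal O_y$ is $\theta$-semistable. Then $H_\theta$ is nef, meaning that it is nonnegative on compact curves. If $\theta$ is also integral and nonzero, then $H_\theta\cdot C>0$ for some curve $C\subset Y_o$.*

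*Proof.* The parameters satisfying the hypothesis form a rational polyhedral cone, so we may assume $\theta$ is integral.

Fix $y$. By [Ki], some semi-invariant whose weight is a positive multiple of $\theta$ is nonzero at $\mathcal O_y$. Semi-invariants of quivers are spanned by determinantal ones [SV]. So there is a map of projectives $f:P\to P'$ such that $\operatorname{Hom}(f,\mathcal O_y)$ is bijective and
$$[P']-[P]=k\sum\theta(e_i)[P_i],\qquad k>0 .$$
Then $s=\det\operatorname{Hom}(f,\mathcal V)$ is a section of a line bundle of class $kH_\theta$, and $s(y)\neq0$. Hence $H_\theta$ is nef.

Suppose $H_\theta$ has degree zero on all curves in $Y_o$, and take $y\in Y_o$. Since $Y_o$ is connected and projective, $s$ vanishes nowhere on $Y_o$. Lemma 2 now gives $\theta(e_i)=0$ for all $i$. ∎

Finally, the negativity lemma [KM, Lemma 3.39] gives the following.

> If $D$ is a divisor supported in $Y_o$ and $-D$ is nef, then $D$ is effective. If moreover $D\neq0$, its support is all of $Y_o$.

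## 4. Proof of Theorem C

### 4.1. The choice of parameters

Let $d$ be any dimension vector not proportional to $\delta$. It may be central. Put $\Lambda=\mathbb Qd+\mathbb Q\delta$. Then $\theta_d$ vanishes on $\Lambda$.

Choose a real parameter $\eta\in\Lambda^\perp$, very close to $\theta_d$, which vanishes on no integral vector outside $\Lambda$. Choose a linear form $\lambda$ with $\lambda(d)=1$ and $\lambda(\delta)=0$. For sufficiently small $\varepsilon>0$, put
$$\zeta=\eta-\varepsilon\lambda,\qquad\theta=\eta-\varepsilon\Big(\lambda-\frac{|\cdot|}{|d|}\Big).\tag{4}$$
The kernels of $\zeta$ and $\theta$ on $\Lambda$ are $\mathbb Q\delta$ and $\mathbb Qd$ respectively. So $\zeta$ is $\delta$-generic, $\theta$ is $d$-generic, and $\Omega_*(d)=\Omega_\theta(d)$.

Let $Y$ be the resolution defined by $\zeta$. All the modules $\mathcal O_y$ are $\eta$-semistable and $\theta_d$-semistable.

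Let $\mathcal A$ be the abelian category of $\eta$-semistable modules. Its dimension vectors lie in $\Lambda$. Since $\delta$ is central, (3) becomes
$$\operatorname{div}M\equiv-\lambda(M)\,H_{\theta_d}\qquad(M\in\mathcal A).\tag{5}$$

Call $M\in\mathcal A$ *positive* if $\lambda(N)>0$ for every nonzero subobject $N\subset M$ in $\mathcal A$. Subobjects of positive objects are positive.

**Lemma 4.** *A $\theta$-semistable module of dimension vector at most $d$ is positive. If $M$ is positive, then $\operatorname{Hom}(\mathcal O_y,M)=0$ for all $y\in Y$.*

*Proof.* The dimension vector of such a module is proportional to $d$, and the module lies in $\mathcal A$. For a nonzero subobject $N$ in $\mathcal A$, the inequality $\theta(N)\le0$ reads $\lambda(N)\ge|N|/|d|>0$.

The image $I$ of a map $\mathcal O_y\to M$ lies in $\mathcal A$. As a quotient of a $\zeta$-stable module it satisfies $\zeta(I)\ge0$, that is, $\lambda(I)\le0$. Positivity of $M$ forces $I=0$. ∎

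### 4.2. The main step

**Proposition 5.** *Suppose $d$ is non-central and $M$ is positive. Then every Jordan–Hölder factor of $M$ in $\mathcal A$ is a Jordan–Hölder factor of $\mathcal O_y$ for every $y\in Y_o$.*

*Proof.* Assume $M\ne0$ and fix $y\in Y_o$. By (5) and Lemma 3, $-\operatorname{div}M$ is nef and nonzero. By the negativity lemma, some prime divisor through $y$ has positive coefficient in $\operatorname{div}M$.

By Lemma 4, $\operatorname{Hom}(\mathcal O_y,M)=0$. Lemma 1(1) therefore gives a nonzero map $M\to\mathcal O_y$. Its image is a subobject of $\mathcal O_y$ in $\mathcal A$. Its kernel is positive and has smaller length than $M$. We conclude by induction. ∎

*Proof of Theorem C.* Since $\Omega_\theta(d)\neq0$, there is a $\theta$-semistable module $M$ of dimension vector $d$, and it is positive. Some Jordan–Hölder factor of $M$ has dimension vector $u$ with $\lambda(u)>0$. Proposition 5 gives $u\le\delta$, and $u\neq\delta$ because $\lambda(\delta)=0$. Since $u\in\lambda(u)d+\mathbb Q\delta$, part 1 follows.

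Now let $\delta=(1,\dots,1)$, and let $U$ be any Jordan–Hölder factor of $M$. Suppose an arrow $a:i\to j$ acts nontrivially on $U$. By Proposition 5 it acts nontrivially on every $\mathcal O_y$ with $y\in Y_o$. So it is an isomorphism between the one-dimensional spaces $(\mathcal O_y)_i$ and $(\mathcal O_y)_j$. Apply Lemma 2 to the corresponding map $P_j\to P_i$. It shows that $a:(S_i)_i\to(S_i)_j$ is bijective. But this is the zero map on a nonzero space.

Hence all arrows act as zero on $U$, so $U$ is some $S_i$ with $e_i\in\Lambda$.

The form $\langle-,-\rangle$ is nonzero and has $\delta$ in its kernel, so $|Q_0|\ge3$. Therefore the plane $\Lambda$, which contains $\delta$, contains at most one $e_i$. Thus $d$ is a multiple of $e_i$. ∎

## 5. Proof of Theorem A

For a consistent dimer model, $R$ is the toric ring of the cone over $\Delta$. Each resolution $Y$ of §3 is toric and is given by a unimodular triangulation of $\Delta$ [IU1]. A lattice point $p\in\Delta$ gives a toric divisor $D_p$, which is compact exactly when $p$ is interior.

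### 5.1. Non-central vectors and multiples of $\delta$

We first show that $Q$ has no loops. A cycle of $Q$ defines a monomial of $R$, that is, a nonnegative integral affine function on $\Delta$. The cycles occurring in $W$ define the constant function $1$.

A loop is a proper factor of one of these cycles, so its function takes values in $[0,1]$. At an interior lattice point it equals $0$ or $1$, so it is constant. This is impossible, because the degree of a loop lies strictly between $0$ and $\deg W$.

Consequently $\Omega_*(e_i)=1$, and Theorem C gives $\Omega_*(d)=0$ for all other non-central $d$.

The value
$$\Omega_*(n\delta)=\mathbb L^{-3/2}[Y]=\mathbb L^{3/2}+(g+b-3)\mathbb L^{1/2}+g\,\mathbb L^{-1/2}$$
is known. It is deduced from [BBS]; see [MP] and [De, Theorem 1.2].

For the rest of this section, $d$ is central and not proportional to $\delta$. We use the notation of §4.1. Every vector of $\Lambda$ is now central.

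### 5.2. Null curves

Call an irreducible compact curve $C$ *null* if $H_\eta\cdot C=0$. For a sheaf $F$ with compact support of dimension at most one, Riemann–Roch gives
$$\eta(F)=\sum_i\eta(e_i)\,\chi(\mathcal V_i\otimes F)=-H_\eta\cdot[F].\tag{6}$$
So the class of $\mathcal O_C$ in $\mathbb Z^{Q_0}$ lies in $\Lambda$ whenever $C$ is null.

**Lemma 6.** *There is at most one torus-invariant null curve. If any null curve exists, then $Y$ has an open toric subset $T^*\mathbb P^1\times\mathbb A^1$, and the null curves are exactly the curves $C_t=\mathbb P^1\times\{t\}$.*

*Proof.* Let $C$ be an invariant null curve. It lies in $Y_o$. For every compact divisor $D$, centrality gives $D\cdot C=-\chi(\mathcal O_D,\mathcal O_C)=0$.

The curve $C$ corresponds to an interior edge $[v,w]$ of the triangulation. Let $p,q$ be the opposite vertices of the two adjacent triangles. After interchanging $v$ and $w$ if necessary,
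$$p+q=cv+(2-c)w\quad\text{for an integer }c\le1 .$$
The intersection numbers of $C$ with $D_p,D_q,D_v,D_w$ are $1,1,-c,c-2$, and those with the other toric divisors vanish. Hence $p,q,w$ lie on $\partial\Delta$, and so does $v$ if $c\ne0$.

If $c<0$, then $w$ is interior to the triangle $pqv$. This is a contradiction.

If $c=1$, choose lattice coordinates in which the four points are the corners of $[0,1]^2$. By symmetry we may assume that an interior lattice point of $\Delta$ has both coordinates $\ge1$. Then $\Delta$ contains a point with both coordinates $>1$. The corner $(1,1)$ is interior to the triangle spanned by that point, $(1,0)$ and $(0,1)$. This is again a contradiction.

So $c=0$, and $p,w,q$ are consecutive lattice points on a side of $\Delta$. The edge $[v,w]$ is the only interior edge at $w$. The two triangles define an open subset $T^*\mathbb P^1\times\mathbb A^1$, which contains $D_w=\mathbb P^1\times\mathbb A^1$.

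The Grothendieck group of sheaves supported on $Y_o$ is that of nilpotent modules, namely $\mathbb Z^{Q_0}$. For any divisor $D$, the number
$$D\cdot C=\chi(\mathcal O_C(D))-\chi(\mathcal O_C)$$
is therefore a linear function of the class of $\mathcal O_C$, and this function vanishes on $\delta$. Since $\Lambda/\mathbb Q\delta$ is one-dimensional, any two invariant null curves are numerically proportional, necessarily with positive ratio. The only toric divisor meeting $C$ negatively is $D_w$. So the two curves have the same $w$, and they coincide.

By the toric cone theorem [CLS, Theorem 6.3.20], any null curve $C'$ is numerically a positive combination of invariant compact curves. These are null because $H_\eta$ is nef. Hence $D_w\cdot C'<0$, so $C'\subset D_w$ and $C'$ is some $C_t$. ∎

**Lemma 7.** *Every object of $\mathcal A$ has support of dimension at most one.*

*Proof.* It suffices to treat a simple object $U$ of $\mathcal A$. By (5) and the negativity lemma, applied with both signs, $\operatorname{div}U=0$.

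Suppose $\operatorname{supp}U$ contains a surface $D$. By Lemma 1(1), $U$ is a subobject or a quotient of $\mathcal O_y$ for every $y\in D$. It is not all of $\mathcal O_y$. So its dimension vector is the indicator vector $1_V$ of a nonempty proper subset $V\subset Q_0$.

The only nonzero vectors of $\Lambda$ with entries in $\{0,1\}$ are then $1_V$, $1_{V^c}$ and $\delta$. Fix $x\in D$. The module $\mathcal O_x$ has exactly one other Jordan–Hölder factor $U'$, of dimension vector $1_{V^c}$. Away from $x$ we have $U'\cong U[\pm1]$, so $D\subset\operatorname{supp}U'$. The same argument shows that $U'$ is a factor of $\mathcal O_y$ for every $y\in D$.

An arrow $i\to j$ acting nontrivially on $U$ or $U'$ therefore gives an isomorphism $\mathcal V_i|_D\cong\mathcal V_j|_D$. Since $U$ and $U'$ are indecomposable, these arrows connect $V$, and they connect $V^c$. As $\eta(1_V)=\eta(1_{V^c})=0$, we get $H_\eta|_D\equiv0$.

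But $D$ is a compact toric surface, so it contains at least three invariant curves. All of them would be null, contrary to Lemma 6. ∎

### 5.3. The value of the invariant

**Proposition 8.** *We have $\Omega_*(d)=\mathbb L^{1/2}$ if there is a $\theta$-stable module of dimension vector $d$, and $\Omega_*(d)=0$ otherwise. In the first case, the supports of these stable modules in $\operatorname{Spec}R$ sweep out the closure of a single one-dimensional torus orbit.*

*Proof.* We may assume there is a $\theta$-stable module $M$ of dimension vector at most $d$. By Lemmas 4, 7 and 1(2), it is a pure one-dimensional sheaf. By (6) and the nefness of $H_\eta$, it is supported on null curves.

Since $\operatorname{End}M=\mathbb C$, it is supported on a single $C_t$, and regular functions on $T^*\mathbb P^1\times\mathbb A^1$ act on it by scalars. The functions vanishing on $C_t$ generate its ideal sheaf. So $M$ is an indecomposable vector bundle on $C_t$:
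$$M\cong M_t:=\mathcal O_{C_t}(n).$$
Its dimension vector $d_0$ does not depend on $t$ and is proportional to $d$. Changing $n$ adds a nonzero multiple of $\delta$. So $n$ and $d_0$ are the same for all such $M$.

*Every $M_t$ is stable.* The $M_t$ form a flat family of modules. The map $D_w\to\operatorname{Spec}R$ identifies the parameter line $\mathbb A^1$ with the closure of a one-dimensional orbit, with $t=0$ mapping to $o$. By openness of stability, some $M_t$ with $t\neq0$ is stable. Rescaling by the grading action of $\mathbb C^*$ shows that all $M_t$ with $t\neq0$ are stable.

King's moduli space is projective over the moduli space of semisimple modules, and $\mathbb C^*$ contracts the latter to a point. So the family has a semistable limit supported over $o$. This limit is stable, because all its stable factors have dimension vector $d_0$. Hence it is $M_0$.

*The moduli stacks.* Consider the exact functor $V\mapsto\mathcal O_{\mathbb P^1}(n)\boxtimes V$ on finite-length sheaves $V$ on $\mathbb A^1$. On $T^*\mathbb P^1$, the sheaf $\mathcal O_{\mathbb P^1}(n)$ has only scalar endomorphisms and has no self-extensions. By the Künneth formula, the functor is bijective on $\operatorname{Hom}$ and on $\operatorname{Ext}^1$. So its image consists of all iterated extensions of the $M_t$.

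For $kd_0\le d$ we obtain a morphism
$$[\mathfrak{gl}_k/GL_k]\longrightarrow\mathfrak M^\theta_{kd_0}$$
which is bijective on isomorphism classes, automorphism groups and tangent spaces. The source is smooth, so the morphism is étale, and hence an isomorphism.

The critical locus of $\operatorname{Tr}W$ is therefore a smooth stack of dimension zero. By the Morse–Bott lemma, the normalized vanishing cycle complex is a rank one local system on it. This local system is trivial, because $\mathfrak{gl}_k$ is contractible and $GL_k$ is connected. The left side of (1) is thus
$$\sum_k\frac{\mathbb L^{k^2}}{[GL_k]}x^{kd_0}=\operatorname{Exp}\Big(\frac{\mathbb L^{1/2}\,x^{d_0}}{\mathbb L^{1/2}-\mathbb L^{-1/2}}\Big).$$
This proves the proposition. ∎

### 5.4. The dimension vectors that occur

Let $z$ be a side of $\Delta$, put $\ell=\ell_z$, and let $x$ be a point of the corresponding one-dimensional orbit. Then
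$$\widehat R_x\cong\mathbb C[[x_1,x_2,t]]^{\mu_\ell},$$
where $\mu_\ell$ acts with weights $(1,-1,0)$. The rank one reflexive modules over this ring are the $\ell$ isotypic components. So each $N_i$ has a local class in $\mathbb Z/\ell$.

The number of classes that occur equals the number of simple $A$-modules supported at $x$. By the derived equivalence, this is the rank of the Grothendieck group of the fibre over $x$. The fibre is a chain of $\ell-1$ rational curves (a point if $\ell=1$), so this rank is $\ell$. Thus all classes occur, and $\widehat A_x$ is Morita equivalent to $\mathbb C[[x_1,x_2,t]]\rtimes\mu_\ell$. The dimension vectors of its simple modules are the indicator vectors of the local classes.

These are the vectors $\alpha^z_k$. To see this, let $I,I'$ be the corner perfect matchings at the two ends of $z$, viewed as $\{0,1\}$-valued functions on arrows. They record the orders of vanishing along the two toric divisors through $x$. So an arrow $a$ changes the local class by $I(a)-I'(a)$, up to an overall sign. The symmetric difference of $I$ and $I'$ is the union of the $\ell$ zigzag paths belonging to $z$ [Br, IU2]. Hence the class is constant on each strip and changes by $\pm1$ between adjacent strips. Since all $\ell$ classes occur, the strips are exactly the classes, in cyclic order.

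The algebra $\mathbb C[x_1,x_2,t]\rtimes\mu_\ell$ is the case $N_1=0$ of [N]. Its stable modules are described by the preprojective algebra of affine type $A_{\ell-1}$ [N, §2.4]. The dimension vector of a stable module is a root. Conversely, for every positive real root and every generic parameter vanishing on it, there is a nilpotent stable module with that dimension vector.

The $\alpha_k^z$ are linearly independent and central, with sum $\delta$. So there is a $\theta$-stable module of dimension vector $d$ supported at $x$ if and only if $d\in\Phi_z$.

By Proposition 8, $\Omega_*(d)=\mathbb L^{1/2}$ for $d\in\bigcup_z\Phi_z$, and $\Omega_*(d)=0$ for all other central $d\notin\mathbb Q\delta$. The last assertion of Proposition 8 shows that the sets $\Phi_z$ are disjoint. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

Here the rank vector need not be $(1,\dots,1)$. We again test against points, but we work on the total space of $K=K_X$ and compute the Jordan–Hölder factors of a general point directly.

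### 6.1. Helices

A *geometric helix* of period $n$ is a sequence of vector bundles $(E_i)_{i\in\mathbb Z}$ such that:

- any $n$ consecutive terms form a full exceptional collection;
- $E_{i-n}=E_i\otimes K$;
- $\operatorname{Ext}^k(E_i,E_j)=0$ for $k>0$ and $i\le j$.

Let $\pi:Y\to X$ be the total space of $K$. Put
$$T=\bigoplus_{i=1}^nE_i,\qquad B=\operatorname{End}(T)^{\rm op},\qquad A=\operatorname{End}(\pi^*T)^{\rm op}.$$
We use the following standard facts [BS, Ke].

The bundles $T$ and $\pi^*T$ identify the derived categories of $X$ and $Y$ with those of $B$ and $A$. The algebra $A$ is the Jacobi algebra of $(Q,W)$, where $Q$ has $\dim\operatorname{Ext}^1_A(S_i,S_j)$ arrows $i\to j$. Shifting the indices of the helix gives the same algebra $A$, with its vertices relabelled cyclically.

Scaling the fibres of $\pi$ grades $A$. The degree zero part is $B$, which has global dimension two. The potential has degree one, and the arrows have degree zero or one. The arrows of degree one correspond to the minimal relations of $B$. Restriction to $B$ is $\pi_*$, and viewing a $B$-module as an $A$-module is pushforward along the zero section.

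The sheaves $\mathcal O_y$ are modules, so Lemma 1 holds on $Y$ with the same proof. The zero section $X$ is the only compact surface in $Y$.

For $F\in D^b(X)$, write $r(F)$ for the rank and put $\deg F=-K\cdot c_1(F)$. These are linear forms in the dimension vector. For an $A$-module $M$, the number $r(M)$ is the coefficient of $X$ in $\operatorname{div}M$. Riemann–Roch gives
$$\langle F,G\rangle=\chi_X(F,G)-\chi_X(G,F)=r(F)\deg G-r(G)\deg F.\tag{7}$$
So the central vectors are those with $r=\deg=0$.

Put $\mu_i=\deg E_i/r(E_i)$. For $i<j<i+n$, equation (7) gives
$$\dim\operatorname{Hom}(E_i,E_j)=r(E_i)\,r(E_j)\,(\mu_j-\mu_i).\tag{8}$$
Hence the $\mu_i$ are nondecreasing. Also $\mu_n-\mu_0=K^2>0$.

Each $E_i$ is slope semistable with respect to $-K$. Indeed, let $C\in|-K|$ be a smooth elliptic curve. Since
$$H^1(\mathcal End(E_i)\otimes K)=\operatorname{Ext}^1(E_i,E_i)^*=0,$$
the bundle $E_i|_C$ has only scalar endomorphisms, so it is stable. Restricting saturated subsheaves to $C$ gives the claim.

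The indecomposable projective $B$-modules are $E_1,\dots,E_n$. The indecomposable injectives are $E_{1-n}[2],\dots,E_0[2]$. In particular, $S_1=E_1$ and $S_n=E_0[2]$.

Projective and injective resolutions show that a $B$-module $N$ has cohomology sheaves only in degrees $-2,-1,0$. They also show that $\mathcal H^0(N)$ is a quotient of a sum of copies of $T$, and that $\mathcal H^{-2}(N)$ is a subsheaf of a sum of copies of $T\otimes K$. By semistability of the $E_i$:

**(Q)** Every quotient sheaf $G$ of $\mathcal H^0(N)$ satisfies $\deg G\ge\mu_1r(G)$.

**(S)** The sheaf $G=\mathcal H^{-2}(N)$ is torsion-free and satisfies $\deg G\le\mu_0r(G)$.

Finally, for $1\le j,k\le n$,
$$\operatorname{Ext}^1_Y(E_j,E_k)=\operatorname{Ext}^1_X(E_j,E_k)\oplus\operatorname{Ext}^2_X(E_k,E_j)^*=0.\tag{9}$$
Any vertex can be labelled $1$, so $Q$ has no loops. Thus $\Omega_*(e_i)=1$ and $\Omega_*(ke_i)=0$ for $k>1$.

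### 6.2. The Jordan–Hölder factors of a point

Suppose $\mu_0<\mu\le\mu_1$. Put
$$\vartheta=\mu r-\deg,\qquad J=\{j\in\{1,\dots,n\}:\mu_j=\mu\}.$$
The set $J$ may be empty. By (8), for $j\in J$ the projective $B$-module $E_j$ equals $S_j$, and $\vartheta(S_j)=0$. By (9), there are no arrows between vertices of $J$.

Let $X^\circ$ be the complement of the finitely many curves of degree zero in $X$.

**Lemma 9.** *For $x\in X^\circ$, the module $\mathcal O_x$ is $\vartheta$-semistable. Every proper submodule $N$ with $\vartheta(N)=0$ is supported on the vertices in $J$.*

*Proof.* Let $N\subset\mathcal O_x$ be a submodule. The long exact sequence of cohomology sheaves gives $\mathcal H^{-2}(N)=0$ and $\mathcal H^{-1}(N)\cong\mathcal H^{-2}(\mathcal O_x/N)$. By (Q) and (S),
$$\vartheta(N)=\vartheta(\mathcal H^0N)-\vartheta(\mathcal H^{-1}N)\le(\mu-\mu_1)\,r(\mathcal H^0N)-(\mu-\mu_0)\,r(\mathcal H^{-1}N)\le0 .$$

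Suppose that $N$ is proper and $\vartheta(N)=0$. Then the torsion-free sheaf $\mathcal H^{-1}(N)$ has rank zero, so $N$ is a sheaf. Let $\tau$ be its torsion subsheaf. Both $\vartheta(\tau)=-\deg\tau$ and $\vartheta(N/\tau)$ are nonpositive, so both vanish.

If $x\in\operatorname{supp}\tau$, then $x$ is an isolated point of this support, because $\deg\tau=0$. We would get a nonzero morphism $\mathcal O_x\to N$. Its composite with the inclusion of modules $N\subset\mathcal O_x$ would be a nonzero scalar, contradicting $N\ne\mathcal O_x$. So $x\notin\operatorname{supp}\tau$.

By (Q) and the equality $\vartheta(N/\tau)=0$, every subsheaf of $N/\tau$ has $\vartheta\ge0$. For $j\notin J$ we have $\mu_j>\mu$, so every nonzero torsion-free quotient of $E_j$ has $\vartheta<0$. Hence every map $E_j\to N$ factors through $\tau$.

The injective map $N_j=\operatorname{Hom}(E_j,N)\to\operatorname{Hom}(E_j,\mathcal O_x)$ is therefore zero. So $N_j=0$. ∎

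**Lemma 10.** *Let $M$ be a $\vartheta$-semistable $A$-module with no nonzero quotient supported on $J$. Then $r(M)\le0$.*

*Proof.* For $x\in X^\circ$, let
$$N_x=\bigoplus_{j\in J}E_j\otimes\operatorname{Hom}(E_j,\mathcal O_x).$$
This is the submodule of $\mathcal O_x$ formed by its components at the vertices of $J$. By Lemma 9, $U_x=\mathcal O_x/N_x$ is $\vartheta$-stable.

The $U_x$ are pairwise non-isomorphic. If $J$ is empty, then $U_x=\mathcal O_x$. Otherwise $U_x[-1]$ is the kernel of the surjection of sheaves $N_x\to\mathcal O_x$, and it fails to be locally free exactly at $x$. So we can choose $x$ such that $U_x$ is not a Jordan–Hölder factor of $M$.

By Lemma 9, the image of a nonzero map $M\to\mathcal O_x$ is either $\mathcal O_x$ or supported on $J$. Both cases are excluded. The kernel of a nonzero map $\mathcal O_x\to M$ lies in $N_x$, so the image has $U_x$ as a factor. This is also excluded. Lemma 1(1) now gives $r(M)\le0$. ∎

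### 6.3. Non-central vectors

Let $d$ be non-central. Since $\theta_d(\delta)=0$ and all entries of $\delta$ are positive, the numbers $\theta_d(e_i)$ take both signs. Relabel the helix so that
$$\theta_d(e_n)>0\ge\theta_d(e_1).$$
By (7), this says $\mu_0r(d)<\deg d\le\mu_1r(d)$. Hence $r(d)>0$, and $\mu=\deg d/r(d)$ satisfies $\mu_0<\mu\le\mu_1$. For this $\mu$ we have $\theta_d=r(d)\vartheta$.

Take $\varepsilon>0$ small, and let $\theta$ be a much smaller $d$-generic perturbation of
$$\theta_d-\varepsilon\Big(r-r(d)\frac{|\cdot|}{|d|}\Big).$$
Let $M$ be $\theta$-semistable of dimension vector $d$. Then $M$ is $\vartheta$-semistable. Moreover, each nonzero submodule $N$ with $\vartheta(N)=0$ satisfies
$$r(N)\ge r(d)\,|N|/|d|>0 .$$

Let $N$ be the smallest submodule such that $M/N$ is supported on $J$. Then $\vartheta(N)=0$, and $N$ has no nonzero quotient supported on $J$. Lemma 10 gives $r(N)\le0$, so $N=0$.

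Thus $M$ is supported on $J$, and so it is a direct sum of modules $S_j$. Since $\theta$ is $d$-generic, $d$ is a multiple of a single $e_j$. This proves part 1.

### 6.4. Central vectors

Let $X$ be del Pezzo, so that $X^\circ=X$. Label the helix so that $\mu_0<\mu_1$, and choose an irrational $\mu$ between them. Then $J$ is empty.

By Lemma 9, every $\mathcal O_x$ with $x\in X$ is $\vartheta$-stable. So is every $\mathcal O_y$ with $y\in Y$, because its restriction to $B$ is $\mathcal O_{\pi(y)}$.

Suppose $U$ is any other $\vartheta$-stable $A$-module. It has no nonzero maps to or from any $\mathcal O_y$, so Lemma 1(1) gives $r(U)<0$. But $\vartheta(U)=0$ and the irrationality of $\mu$ force $r(U)=0$. Hence the $\vartheta$-semistable $A$-modules are exactly the finite-length sheaves on $Y$.

The parameter $\vartheta$ vanishes on every central $d$. If $d\notin\mathbb Q\delta$, there are no semistable modules of dimension vector $d$ for $\vartheta$, and so none for nearby generic parameters. Thus $\Omega_*(d)=0$.

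For $d=k\delta$, a nearby generic parameter has the same semistable modules as $\vartheta$. By the description above, an $A$-module is $\vartheta$-semistable exactly when its restriction to $B$ is. The semistable $B$-modules of dimension vector $k\delta$ form the stack $\operatorname{Coh}_k(X)$ of sheaves of length $k$.

The potential is linear in the arrows of degree one. Dimensional reduction [Da2, Appendix A] therefore gives
$$[\mathfrak M^\vartheta_{k\delta}]_{\rm vir}=\mathbb L^{\chi_X(k\delta,k\delta)/2}\,[\operatorname{Coh}_k(X)]=[\operatorname{Coh}_k(X)].$$
The motivic Feit–Fine formula [BM], extended from $\mathbb A^2$ to $X$ by the power structure, reads
$$\sum_k[\operatorname{Coh}_k(X)]\,q^k=\operatorname{Exp}\Big(\frac{[X]}{\mathbb L-1}\cdot\frac q{1-q}\Big).$$
Comparing with (1) gives
$$\Omega_*(k\delta)=\mathbb L^{-1/2}[X]=\mathbb L^{3/2}+\rho\,\mathbb L^{1/2}+\mathbb L^{-1/2}.$$
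This completes the proof of Theorem B. ∎

## 7. A nonabelian counterexample

Triviality of the attractor invariants has been expected for quivers with potential describing noncompact Calabi–Yau threefolds in general [AB2, Introduction]. It does not hold in that generality.

Let $G=PSL_2(\mathbb F_7)\subset SL_3(\mathbb C)$, and label its irreducible representations by their dimensions. The character table gives
$$\mathbf 3\otimes\mathbf 3=\bar{\mathbf 3}\oplus\mathbf 6,\qquad\mathbf 3\otimes\mathbf 7=\mathbf 6\oplus\mathbf 7\oplus\mathbf 8,\qquad\mathbf 3\otimes\mathbf 8=\mathbf 3\oplus\mathbf 6\oplus\mathbf 7\oplus\mathbf 8 .$$
Take the McKay quiver with its cubic potential, and put $d=e_{\mathbf 7}+e_{\mathbf 8}$. Then $\langle e_{\mathbf 3},d\rangle=\pm1$, so $d$ is non-central.

The full subquiver on $\{\mathbf 7,\mathbf 8\}$ has one loop at each vertex and one arrow in each direction. For any $d$-generic $\theta$, its moduli space of stable representations is $\mathbb A^3$. The coordinates are the two loops and the product of the two arrows. The function $\operatorname{Tr}W$ is homogeneous of degree $3$ for the weights $(1,1,2)$.

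A critical point is a stable $A$-module, so it is supported over a single point of $\operatorname{Spec}R$. Since $d$ is non-central, that point is $o$, and the module is nilpotent. Hence the origin is the only critical point. Its Milnor number is
$$(3-1)(3-1)\big(\tfrac32-1\big)=2 .$$
So $\Omega_*(d)$ is the class of a two-dimensional vanishing cohomology group, and it is nonzero. The hypothesis on $\delta$ in Theorem C(2) therefore cannot be dropped.
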